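\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb, enumerate}
\newcommand{\real}{{\rm Re}\,}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that every holomorphic map from a compact bordered Riemann surface into a smoothly bounded pseudoconvex domain, in a Stein manifold of dimension at least two, is a limit of proper holomorphic maps which are smooth up to the boundary. The domain may be of infinite type and its boundary may have Levi flat pieces. As an application, the Perron--Bremermann envelope of any continuous boundary function is computed by smooth attached discs.
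\end{abstract}

\title[Holomorphic curves attached to pseudoconvex boundaries]{Smooth holomorphic curves attached to weakly pseudoconvex boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

By a classical theorem of C. Carath\'eodory, every holomorphic self-map of the unit disc is a limit of finite Blaschke products. In higher dimension, finite Blaschke products are replaced by holomorphic discs which are smooth up to the boundary and attached to the boundary of a given domain, and already their existence is a nontrivial matter. For strongly convex domains it follows from the work of L. Lempert \cite{le}. F. Forstneri\v c and J. Globevnik \cite{fo-gl} constructed such a disc through every point of a smooth strongly pseudoconvex domain in $\C^n$, $n\geq 2$ (see also \cite{co-su-tu, jo}). In the same paper, they showed that every point of a smooth weakly pseudoconvex domain lies on a proper holomorphic disc, and that this fails without pseudoconvexity. Proper discs were later constructed in all Stein manifolds of dimension at least two by J. Globevnik \cite{gl} (see also \cite{dr}), and B. Drinovec Drnov\v sek and F. Forstneri\v c \cite{dr-fo} proved an approximation theorem by proper maps for arbitrary bordered Riemann surfaces.

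In the weakly pseudoconvex case, these proper maps are the result of infinitely many modifications, and the constructions give no regularity at the boundary. To our knowledge, it has remained open whether every point of such a domain lies on a proper disc which is smooth, or merely continuous, up to the boundary. The strongly pseudoconvex case rests on the fact that points near the boundary are centers of small attached discs. Near a Levi flat piece of the boundary there are no such discs (see Example \ref{exflat}).

We show that pseudoconvexity alone is nevertheless sufficient, and that the full analogue of Carath\'eodory's theorem holds. Let $\overline R=R\cup bR$ be a compact connected bordered Riemann surface. We call a map $g:\overline R\to\overline D$ an {\it attached curve} if it is of class $\mathcal C^\infty$ on $\overline R$, holomorphic on $R$, and satisfies $g(R)\subset D$ and $g(bR)\subset bD$. When $R$ is the unit disc we speak of an {\it attached disc}.

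\begin{theorem}\label{theo1}
Let $D$ be a relatively compact pseudoconvex domain with $\mathcal C^\infty$ boundary in a Stein manifold of dimension $n\geq 2$. Let $f:\overline R\to D$ be of class $\mathcal C^2$ and holomorphic on $R$, let $A\subset R$ be a finite set and let $\ell\geq 0$ be an integer. Then $f$ is the limit, uniformly on compact subsets of $R$, of attached curves $g:\overline R\to \overline D$ which are transverse to $bD$ and have the same $\ell$-jet as $f$ at each point of $A$. If $bD$ is real-analytic, these curves can be chosen to extend holomorphically across $bR$.
\end{theorem}

In particular, an attached disc passes through any point of $D$ in any direction, and the Kobayashi--Royden metric and the Lempert function of $D$ can be computed with attached discs alone. Note that the complex structure of $R$ is kept fixed.

\vspace{0.5cm}

Our construction also controls the boundary values of the curves in the $L^2$ norm, which makes it suitable for pluripotential theory. According to E. Poletsky \cite{po} and S. Bu and W. Schachermayer \cite{bu-sc}, the largest plurisubharmonic minorant of a function is the infimum of its averages over boundaries of holomorphic discs; J.-P. Rosay \cite{ro} extended this to all complex manifolds. F. L\'arusson and E. Poletsky \cite{la-po} studied when the boundaries of the discs can be confined to a given open subset. For the Dirichlet problem, the data are only given on $bD$, and one would like to confine them to $bD$. This is always possible:

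\begin{theorem}\label{theo2}
Let $D$ be as in Theorem \ref{theo1} and let $\varphi: bD\to\R$ be continuous. Let $u_\varphi$ be the supremum of all plurisubharmonic functions $v$ on $D$ such that $\limsup_{y\to q}v(y)\leq\varphi(q)$ for all $q\in bD$. Then, for every $x\in D$,
$$u_\varphi(x)=\inf\left\{\frac1{2\pi}\int_0^{2\pi}\varphi\big(g(e^{it})\big)\,dt \ \Big|\ g \mbox{ is an attached disc, } g(0)=x\right\}.$$
\end{theorem}

Most of the proof deals with finite towers of small discs, each disc being centered at a boundary point of the previous one. These are smooth Hardy martingales in the sense of \cite{ga}. We build towers which end exactly on $bD$ by solving equations of Bishop's type \cite{bi}. If such a disc has its center on $bD$, we lift a short arc of its boundary into $D$, at a place where towers are already available; this pushes the center inside. The same deformation is used to propagate the extension of CR functions, see A. Tumanov \cite{tu}. The maximum principle then shows that every boundary point is reached. Finally, we turn towers into curves by a lacunary substitution. As an approximate procedure this is well known \cite{po, bu-sc, fo-gl}. Here the error decays faster than any power of the frequency, while the linearized boundary problem can be solved with a polynomial loss, so that one application of the contraction principle attaches the curve exactly.

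\vspace{0.5cm}

Section 2 collects the boundary problems and the consequences of pseudoconvexity that we use, and introduces towers. In Section 3 we construct a smooth family of towers whose centers fill a collar of $bD$. In Section 4 we pass from towers to curves. Theorems \ref{theo1} and \ref{theo2} are proved in Section 5.

\section{Preliminaries}

We write $\Delta$ for the unit disc and $\T$ for the unit circle. Integrals and $L^2$ norms on circles and tori refer to the normalized Lebesgue measure. Smooth means of class $\mathcal C^\infty$.

\subsection{Boundary problems on the disc}

Fix $0<\alpha<1$. For $k\geq 1$, let $\mathcal C^{k,\alpha}$ be the H\"older space of real functions on $\T$, and let $\mathcal A^{k,\alpha}$ be the space of holomorphic functions on $\Delta$ of class $\mathcal C^{k,\alpha}$ on $\overline\Delta$. The Schwarz integral $\mathcal S:\mathcal C^{k,\alpha}\to\mathcal A^{k,\alpha}$, characterized by $\real \mathcal S\phi=\phi$ on $\T$ and $\mathcal S\phi(0)\in\R$, is bounded by Privalov's theorem.

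\begin{lemma}\label{lemlin}
Let $a:\T\to\C$ be of class $\mathcal C^{k,\alpha}$ with $\real a>0$. Set $\beta=-i\mathcal S(\arg a)$ and $b=ae^{\beta}$, so that $b>0$ on $\T$.
\begin{enumerate}[i)]
\item The solutions $v\in\mathcal A^{1,\alpha}$ of $2\real(av)=\phi\in\mathcal C^{k,\alpha}$ are the functions
$$v=e^\beta\big(\mathcal S(\phi/2b)+ic\big)\in \mathcal A^{k,\alpha},\qquad c\in\R.$$
\item The map $(u,s)\mapsto 2\real(a\zeta u)-s$ is an isomorphism of $\mathcal A^{k,\alpha}\times\R$ onto $\mathcal C^{k,\alpha}$. If $\real(a\zeta u)\leq 0$ on $\T$, then $u=0$.
\item If $a>0$, then $u\mapsto 2\real(au)$ is an isomorphism between the subspaces of $\mathcal A^{k,\alpha}$ and $\mathcal C^{k,\alpha}$ formed by the functions vanishing at $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v=e^\beta w$ we have $\real(av)=b\,\real w$. This gives i) and iii). The equation $2b\,\real(\zeta w)=\phi+s$ has a solution $w$, necessarily unique, exactly when $(\phi+s)/b$ has mean zero, and this condition determines $s$. Finally, $\real(\zeta w)$ has mean zero, so it is nonpositive only if $w=0$.
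\end{proof}

We will use the following form of the reflection principle (see \cite{ch}). A holomorphic disc of class $\mathcal C^{1,\alpha}$ whose boundary lies in a smooth totally real submanifold is smooth on $\overline\Delta$, and it extends holomorphically across $\T$ if the submanifold is real-analytic.

\begin{lemma}\label{lemreg}
Let $u\in\mathcal A^{1,\alpha}$ satisfy $\Phi(\zeta,u(\zeta))=0$ on $\T$, where $\Phi(\zeta,w)$ is a smooth real function on an open subset of $\T\times\C$ with $\Phi_w\neq0$. Then $u$ is smooth on $\overline\Delta$. If the surface $\{\Phi=0\}$ is real-analytic, then $u$ extends holomorphically across $\T$.
\end{lemma}

\begin{proof}
Each tangent plane of $\{\Phi=0\}\subset\C^2$ meets $\{0\}\times\C$ in a real line, hence is totally real. Apply the reflection principle to the disc $(\zeta,u(\zeta))$.
\end{proof}

\begin{remark}\label{remift}
In Section 3 we solve equations of this kind which depend smoothly on finitely many parameters, and whose linearization is as in ii) or iii) of Lemma \ref{lemlin}. Composition with a smooth function is a smooth operation on H\"older spaces (see \cite{hi-ta}). Suppose that a fixed function is a solution, with invertible linearization, for all parameters in a compact set. Then the implicit function theorem in $\mathcal A^{1,\alpha}$ gives a unique nearby solution for all parameters in a neighborhood of this set.

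These solutions are jointly smooth in the parameters and in $\zeta\in\overline\Delta$. Indeed, each of them is smooth by Lemma \ref{lemreg}. The linearization at it is still invertible for $k=1$ and still satisfies $\real a>0$, so it is invertible for every $k$ by Lemma \ref{lemlin} i). By uniqueness and the implicit function theorem in $\mathcal A^{k,\alpha}$, the solution is a smooth function of the parameters with values in $\mathcal A^{k,\alpha}$, for every $k$.
\end{remark}

\subsection{Pseudoconvex domains}

From now on, $D$ is as in Theorem \ref{theo1}, and the ambient Stein manifold $X$ is a closed submanifold of some $\C^d$. By \cite{do-gr}, $D$ is Stein and there is a holomorphic retraction $\pi:\mathcal N\to X$ defined on a neighborhood $\mathcal N$ of $X$ in $\C^d$. We fix a smooth function $\rho$ on $X$ such that $D=\{\rho<0\}$ and $d\rho\neq0$ on $\{\rho=0\}$. We extend it to $\mathcal N$ by requiring $\rho=\rho\circ\pi$. We also fix a smooth exhaustion function $\tau$ of $D$ such that $\tau-|z|^2$ is plurisubharmonic.

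The maximum principle for $\tau$ gives the usual {\it continuity principle}. Let $h_t:\overline R\to X$ be a continuous family of maps, holomorphic on $R$ and indexed by an interval, with $h_t(bR)\subset D$ for all $t$. If $h_t(\overline R)\subset D$ for one value of $t$, then this holds for all $t$.

\begin{lemma}\label{lemsmall}
There is $\delta_0>0$ with the following property. Let $h:\overline\Delta\to X$ be continuous and holomorphic on $\Delta$, with image of diameter less than $\delta_0$. If $h(\T)\subset\overline D$ then $h(\overline\Delta)\subset\overline D$, and if $h(\T)\subset D$ then $h(\overline\Delta)\subset D$.
\end{lemma}

\begin{proof}
Near $q\in bD$, choose holomorphic coordinates and let $\nu$ be the inner normal at $q$. There are $t_q>0$ and a neighborhood $U_q$ of $q$ such that $U_q+t_q\nu\subset D$ and $(U_q\cap\overline D)+t\nu\subset D$ for $0<t\leq t_q$. By compactness, there is $\delta_0>0$ such that every subset of $X$ of diameter less than $\delta_0$ which meets $bD$ lies in some $U_q$. If $h(\overline\Delta)$ misses $bD$ there is nothing to prove. Otherwise apply the continuity principle to $h+t\nu$, for $0<t\leq t_q$ in the first case and for $0\leq t\leq t_q$ in the second.
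\end{proof}

\begin{lemma}\label{lemhopf}
Let $g:\overline R\to\overline D$ be smooth and holomorphic on $R$, and assume that $g(R)\not\subset bD$. Then $g(R)\subset D$, and the outer normal derivative of $\rho\circ g$ is positive at every point of $bR\cap g^{-1}(bD)$.
\end{lemma}

\begin{proof}
By pseudoconvexity, the complex Hessian $\mathcal L_\rho$ of $\rho$ satisfies
$$\mathcal L_\rho(x;v)\geq -C|v|\,|\partial\rho(x)v|-C|\rho(x)|\,|v|^2,\qquad x\in\overline D,\ v\in T_xX.$$
Since $g'$ is bounded, the nonpositive function $w=\rho\circ g$ satisfies $w_{\zeta\overline\zeta}+C'|\nabla w|-C'w\geq0$ in local coordinates. The two claims follow from Hopf's strong maximum principle and boundary point lemma.
\end{proof}

\begin{example}\label{exflat}
Let $D\subset\{\real z_2<0\}\subset\C^2$ be a smooth bounded convex domain whose boundary contains an open subset $\Sigma$ of $\{\real z_2=0\}$. A disc with boundary in $\Sigma$ lies in $\{\real z_2=0\}$. Thus the boundary of an attached disc has to leave $\Sigma$, however close its center is to a given point of $\Sigma$. The construction of attached discs therefore cannot be local.
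\end{example}

\subsection{Towers of discs}

Given a smooth map $Z:\T^k\to\C^d$ and $0\leq i\leq k$, let $Z_i(\xi_1,\ldots,\xi_i)$ be the average of $Z$ over the variables $\xi_{i+1},\ldots,\xi_k$.

\begin{definition}
The map $Z$ is a {\it tower} of height $k$ if, for each $1\leq i\leq k$ and all $\xi_1,\ldots,\xi_{i-1}$, the map $\xi_i\mapsto Z_i(\xi_1,\ldots,\xi_i)$ extends holomorphically to $\Delta$. These extensions to $\overline\Delta$ are the {\it discs} of the tower, and the point $Z_0$ is its {\it center}. The tower is {\it small} if all its discs lie in $X$ and have diameter less than $\delta_0$.
\end{definition}

Equivalently, $Z$ is a tower if the last nonzero entry of $j$ is positive for every $j\in\mathbb Z^k\setminus\{0\}$ such that the Fourier coefficient $\widehat Z(j)$ is nonzero. In particular, the derivative of a smooth family of towers with respect to a parameter is a tower. The height of a tower can be increased by adding dummy variables. Towers can also be {\it stacked}. Namely, let $h$ be a holomorphic disc, and let $Z(\zeta,\xi)$ be a smooth map on $\T\times\T^k$ such that each $Z(\zeta,\cdot)$ is a tower centered at $h(\zeta)$. Then $Z$ is a tower of height $k+1$ centered at $h(0)$, whose discs are $h$ and the discs of the towers $Z(\zeta,\cdot)$.

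The disc $Z_i(\xi_1,\ldots,\xi_{i-1},\cdot)$ is centered at $Z_{i-1}(\xi_1,\ldots,\xi_{i-1})$. Hence Lemma \ref{lemsmall} and a descending induction on $i$ give:

\begin{lemma}\label{lemtower}
If a small tower takes its values in $\overline D$ (resp. in $D$), then all its discs, and its center, lie in $\overline D$ (resp. in $D$).
\end{lemma}

\section{Construction of attached towers}

The goal of this section is the following substitute for the small attached discs of the strongly pseudoconvex case. We need towers ending on the nearby level sets of $\rho$ as well.

\begin{theorem}\label{theocollar}
There exist a collar $\Omega=\{x\in X\ |\ -c_0<\rho(x)<0\}$, an open neighborhood $\mathcal O$ of $\Omega\times\{0\}$ in $X\times\R$, an integer $k$, and a smooth map $W:\mathcal O\times\T^k\to X$, such that:
\begin{enumerate}[i)]
\item for all $(x,s)\in\mathcal O$, the map $W_{x,s}=W(x,s,\cdot)$ is a small tower centered at $x$, and $\rho\circ W_{x,s}\equiv s$,
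\item the function $\omega(x)=\|W_{x,0}-x\|_{L^2(\T^k)}$ tends to $0$ as $x\in\Omega$ tends to $bD$.
\end{enumerate}
\end{theorem}

\subsection{Local families}

In order to be patched together, local families of towers must be joined to the constant ones. This leads to the next definition.

\begin{definition}
A {\it ramp} on an open set $U\subset X$ is a smooth map $Z:U\times[0,1]\times\T^k\to X$ such that, for all $(x,t)\in U\times[0,1]$:
\begin{enumerate}[i)]
\item $Z_{x,t}=Z(x,t,\cdot)$ is a small tower centered at $x$, and $Z_{x,0}\equiv x$,
\item $\rho\circ Z_{x,t}$ is a constant $\sigma(x,t)$, and $d_x\sigma(x,t)\neq0$.
\end{enumerate}
We call $\sigma$ the {\it level} of the ramp. A point $p\in bD$ is {\it good} if there is a ramp on a neighborhood of $p$ with $\sigma(p,1)>0$.
\end{definition}

Note that $\sigma(x,0)=\rho(x)$. By Lemma \ref{lemtower},
\begin{equation}\label{eqsign}
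\sigma(x,t)\leq0\ \Longrightarrow\ \rho(x)\leq0,\qquad\qquad \rho(x)\geq0\ \Longrightarrow\ \sigma(x,t)\geq0.
\end{equation}
Since $d_x\sigma\neq0$, the second implication gives
\begin{equation}\label{eqtan}
x\in bD,\ \ \sigma(x,t)=0\quad\Longrightarrow\quad d_x\sigma(x,t)\ \mbox{ is a positive multiple of }\ d\rho(x)|_{T_xX}.
\end{equation}

\begin{prop}\label{propgood}
Every point of $bD$ is good.
\end{prop}

\begin{proof}
The good points form an open subset of $bD$. Assume that its complement is not empty, and let $p$ be a point of the complement where $|z|$ is maximal. Since $n\geq2$, we can choose $\C$-linearly independent vectors $e,\nu\in T_pX$ with $\partial\rho(p)\nu=1$. For $x\in X$ near $p$, and for small $r\geq0$ and $u\in\mathcal A^{1,\alpha}$, consider the disc
$$h(\zeta)=\pi\big(x+\zeta(re+u(\zeta)\nu)\big),$$
which is centered at $x$. We will solve, for the unknown $(u,s)\in\mathcal A^{1,\alpha}\times\R$, equations of the form
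\begin{equation}\label{eqbishop}
S(h(\zeta),\zeta)=s,\qquad \zeta\in\T,
\end{equation}
where $S$ is a smooth real function. The linearization of (\ref{eqbishop}) is $(\dot u,\dot s)\mapsto2\real(a\zeta\dot u)-\dot s$, where $a(\zeta)$ is the complex derivative of $S(\pi(\cdot),\zeta)$ in the direction $\nu$ at $x+\zeta(re+u(\zeta)\nu)$. It is invertible when $\real a>0$, by Lemma \ref{lemlin} ii).

In that case the solution also satisfies $d_xs\neq0$ at $x=p$. Indeed, assume that $d_xs=0$ and differentiate (\ref{eqbishop}) with respect to $x$ in the directions $\nu$ and $i\nu$. We get two solutions $v$ of $\real(av)=0$, with $v(0)=1$ and $v(0)=i$ respectively. This contradicts Lemma \ref{lemlin} i).

\smallskip

{\it Step 1.} Take $S(y,\zeta)=\rho(y)$. For $(x,r)=(p,0)$, the pair $(u,s)=(0,0)$ is a solution with $a=1$. By Remark \ref{remift}, we obtain a smooth family of solutions for $x$ near $p$ and $0\leq r\leq r_0$, where $r_0>0$. We may assume that $\real a>0$ and that the discs $h$ have diameter less than $\delta_0$. By uniqueness, $h\equiv x$ when $r=0$. Hence these discs, with $r=tr_0$, form a ramp of height one on a small neighborhood of $p$.

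Let $u_0$, $h_0$ and $a_0$ correspond to $(x,r)=(p,r_0)$. Since $p$ is not good, (\ref{eqsign}) shows that the corresponding value of $s$ is $0$, that is, $h_0(\T)\subset bD$. The disc $h_0$ is not constant, because $h_0'(0)=r_0e+u_0(0)\nu\neq0$. Therefore $\int_\T|h_0|^2>|p|^2$, and $|h_0(\zeta_0)|>|p|$ for some $\zeta_0\in\T$. By the choice of $p$, the point $h_0(\zeta_0)$ is good. Let $Z'$ be a ramp on a neighborhood $U'$ of this point whose level $\sigma'$ satisfies $\sigma'(h_0(\zeta_0),1)>0$.

\smallskip

{\it Step 2.} Choose an open arc $I\ni\zeta_0$ with $h_0(\overline I)\subset U'$, and a smooth function $\chi:\T\to[0,1]$ with support in $I$ such that $\chi(\zeta_0)=1$. For $0\leq\lambda\leq1$ and $y$ near $h_0(\zeta)$, set
$$S_\lambda(y,\zeta)=\begin{cases}\sigma'(y,\lambda\chi(\zeta)), & \zeta\in I,\\ \rho(y), & \zeta\notin I.\end{cases}$$
This is a smooth function of $(y,\zeta,\lambda)$. By (\ref{eqsign}), $S_\lambda(h_0(\zeta),\zeta)\geq0$ on $\T$. Let $\mu(\lambda)$ be the maximum of this function on $\T$. Then $\mu$ is continuous and $\mu(0)=0<\mu(1)$. Put $\lambda_0=\inf\{\lambda\ |\ \mu(\lambda)>0\}<1$.

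We now consider (\ref{eqbishop}) with $S=S_\lambda$ and $r=r_0$. For $x=p$ and $0\leq\lambda\leq\lambda_0$, the pair $(u_0,0)$ is a solution. By (\ref{eqtan}), its coefficient $a$ is the product of $a_0$ by a positive function, so that $\real a>0$. Remark \ref{remift} gives a smooth family of solutions for $x$ near $p$ and $0\leq\lambda\leq\lambda_1$, provided that $\lambda_1>\lambda_0$ is close enough to $\lambda_0$. These solutions are close to $(u_0,0)$, so they still satisfy $\real a>0$ and their discs have diameter less than $\delta_0$. By the definition of $\lambda_0$, we can choose $\lambda_1$ with $\mu(\lambda_1)>0$.

On each of the resulting discs $h$, stack the towers $Z'_{h(\zeta),\lambda\chi(\zeta)}$ for $\zeta\in I$, and the constant towers for $\zeta\notin I$. We get a smooth family of small towers centered at $x$, on which $\rho\equiv s$. For $\lambda=0$ these are, by uniqueness, the discs of Step 1 with $r=r_0$. Let first $r$ increase from $0$ to $r_0$, and then $\lambda$ increase from $0$ to $\lambda_1$, using a smooth parametrization which is stationary near the junction. This defines a ramp on a neighborhood of $p$.

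\smallskip

{\it Step 3.} Let $u_1$ and $h_1$ correspond to $(x,\lambda)=(p,\lambda_1)$. Since $p$ is not good, we have again $s=0$, that is, $S_{\lambda_1}(h_1(\zeta),\zeta)=0$ on $\T$. By (\ref{eqsign}), it follows that
$$0\geq\rho\circ h_1-\rho\circ h_0=2\real\big(\tilde a\,\zeta(u_1-u_0)\big)\quad\mbox{on }\T,$$
where
$$\tilde a=\int_0^1\partial\rho\Big(p+\zeta\big(r_0e+(u_0+t(u_1-u_0))\nu\big)\Big)\nu\,dt.$$
For $\lambda_1$ close to $\lambda_0$, the function $\tilde a$ is close to $a_0$, so $\real\tilde a>0$. Lemma \ref{lemlin} ii) gives $u_1=u_0$. Then $\mu(\lambda_1)=0$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{theocollar}}

We patch the local ramps by placing them on disjoint arcs of the boundary of one more disc.

By Proposition \ref{propgood}, there are finitely many ramps $Z^i$ of a common height, on open sets $U_i$ and with levels $\sigma_i$, and smooth functions $\psi_i:X\to[0,1]$ with compact support in $U_i$, with the following property. For each $q\in bD$ there is an index $i$ such that $\psi_i(q)=1$ and $\sigma_i(q,1)>0$. Choose smooth functions $\chi_i$ from $\T$ onto $[0,1]$ whose supports are pairwise disjoint and do not contain $1$. For $q\in X$, $y\in X$ close to $q$, and $0\leq\lambda\leq1$, put
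$$Z_{q,\lambda}(y,\zeta,\xi)=y+\sum_i\Big(Z^i_{y,\lambda\psi_i(q)\chi_i(\zeta)}(\xi)-y\Big),$$
where the terms with $\psi_i(q)=0$ are omitted. This map is smooth in all its variables, and at most one term of the sum is nonzero. Thus $Z_{q,\lambda}(y,\zeta,\cdot)$ is a small tower centered at $y$, on which $\rho$ takes a constant value $S_{q,\lambda}(y,\zeta)$. This value is either $\rho(y)$ or one of the numbers $\sigma_i(y,\lambda\psi_i(q)\chi_i(\zeta))$.

For $q\in bD$ we have $S_{q,\lambda}(q,\zeta)\geq0$ by (\ref{eqsign}). The function
$$\mu(q,\lambda)=\max_{\zeta\in\T}S_{q,\lambda}(q,\zeta)$$
is continuous on $bD\times[0,1]$, and $\mu(q,0)=0<\mu(q,1)$. It is nondecreasing in $\lambda$, because each $\chi_i$ takes all values in $[0,1]$.

Choose a smooth vector field $\nu(q)\in T_qX$ near $bD$ with $\partial\rho(q)\nu(q)=1$. We look for discs
$$B(\zeta)=\pi\big(q+u(\zeta)\nu(q)\big),\qquad u\in\mathcal A^{1,\alpha},\quad u(1)=0,$$
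which satisfy
\begin{equation}\label{eqglobal}
S_{q,\lambda}(B(\zeta),\zeta)=\rho(q),\qquad\zeta\in\T.
\end{equation}
At $\zeta=1$ this equation holds automatically. For $(q,\lambda)$ in the compact set $\{\mu=0\}$, the function $u=0$ is a solution. By (\ref{eqtan}), the linearization at this solution is as in Lemma \ref{lemlin} iii). Hence (\ref{eqglobal}) has a smooth family of solutions $u$ for $(q,\lambda)$ in a neighborhood $\mathcal U$ of $\{\mu=0\}$ in $X\times[0,1]$. After shrinking $\mathcal U$, the discs $B$ have diameter less than $\delta_0$, and the function $w\mapsto\rho(q+w\nu(q))$ has no critical point on $u(\overline\Delta)$.

By compactness, $\{\mu\leq\kappa\}\subset\mathcal U$ for some $\kappa>0$. For each $q\in bD$, the condition $0<\mu(q,\lambda)<\kappa$ defines a nonempty interval of values of $\lambda$, and this condition is open in $q$. A partition of unity therefore gives a smooth function $\lambda:bD\to[0,1]$ with $0<\mu(q,\lambda(q))<\kappa$. We extend it smoothly, with values in $[0,1]$, to a neighborhood of $bD$. For $q$ near $bD$, let $B_q$ be the disc corresponding to $(q,\lambda(q))$, and let
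$$Y_q(\zeta,\xi)=Z_{q,\lambda(q)}(B_q(\zeta),\zeta,\xi).$$
Then $Y_q$ is a small tower whose first disc is $B_q$. Moreover $\rho\circ Y_q\equiv\rho(q)$ and $Y_q(1,\cdot)\equiv B_q(1)=q$.

Let $q\in bD$. By Lemma \ref{lemtower}, $B_q(\overline\Delta)\subset\overline D$. Since $\mu(q,\lambda(q))>0$, the corresponding function $u$ is not identically zero, hence not constant. Thus $u(\Delta)$ is open, and so $B_q(\Delta)\not\subset bD$. Lemma \ref{lemhopf} yields
$$\frac{\partial}{\partial r}\Big|_{r=1}\rho(B_q(r))>0.$$
Now consider the map $\Psi(q,r)=(B_q(r),\rho(q))$. Its restriction to $\{r=1\}$ parametrizes the hypersurface $\{(x,s)\in X\times\R\ |\ \rho(x)=s\}$, and we have just seen that $\partial\Psi/\partial r$ is transverse to this hypersurface along $bD\times\{1\}$. Hence $\Psi$ is a diffeomorphism from a neighborhood of $bD\times\{1\}$ in $X\times[0,1]$ onto a neighborhood of $bD\times\{0\}$ in $\{\rho(x)\leq s\}$. Let $\mathcal O$ be the image of the part where $r<1$. It contains $\Omega\times\{0\}$ if $c_0$ is small. For $(x,s)=\Psi(q,r)\in\mathcal O$, define
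$$W_{x,s}(\zeta,\xi)=Y_q\left(\frac{\zeta+r}{1+r\zeta},\xi\right).$$
This is a small tower centered at $B_q(r)=x$, on which $\rho\equiv s$. This proves i). If $s=0$ and $x$ tends to $bD$, then $r\to1$. Hence $x-q\to0$, and $(\zeta+r)/(1+r\zeta)\to1$ for all $\zeta\neq-1$. Since the maps $Y_q$, $q\in bD$, are uniformly Lipschitz and $Y_q(1,\cdot)\equiv q$, we obtain ii). \qed

\section{From towers to curves}

We regard $\overline R$ as a domain with real-analytic boundary in an open Riemann surface. Near each component of $bR$ there is a holomorphic coordinate $\zeta$ which maps this component onto $\T$, and in which $\overline R$ is given by $|\zeta|\leq1$. Choose $r_1<r_2<1$ so that the annulus $\A=\{r_1\leq|\zeta|\leq1\}$ lies in the domain of this coordinate and misses the finite set $A$. We write as if $bR$ were connected. In general the annuli are taken disjoint, and $\A$, $\Delta$ and the circle of the variable $\zeta$ stand for disjoint unions of one copy for each component; nothing else changes.

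Let $\vartheta:\overline R\to[0,1]$ be a smooth function with support in $\{r_1<|\zeta|\leq1\}$ and equal to $1$ for $|\zeta|\geq r_2$. For $v$ holomorphic on the interior of $\A$, we set
$$\mathcal Ev=\vartheta v-\mathcal Kv,\qquad \mathcal Kv=\eta\,\mathcal K_0\big(v\,\overline\partial\vartheta/\eta\big).$$
Here $\mathcal K_0$ is the solution operator of $\overline\partial$ given by a Cauchy kernel on the open Riemann surface, and $\eta$ is a holomorphic function which vanishes to order $\ell+1$ on $A$ and nowhere else. Then $\mathcal Ev$ is holomorphic on $R$ and its $\ell$-jets vanish on $A$. The function $\mathcal Kv$ is holomorphic in a fixed neighborhood of $bR$, and for every $l$
\begin{equation}\label{eqK}
\sup_{\overline R}|\mathcal Kv|+\|\mathcal Kv\|_{\mathcal C^l(bR)}\leq C_l\sup_{r_1<|\zeta|\leq r_2}|v|.
\end{equation}
We apply $\mathcal E$ and $\mathcal K$ to $\C^d$-valued maps componentwise.

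\subsection{Lacunary substitution}

Let $Q:\T\times\T^k\to\C^d$ be a smooth map such that each $Q(\zeta,\cdot)$ is a tower centered at $0$. If $\widehat Q(j)\neq0$, where $j=(j_0,\ldots,j_k)$, then $(j_1,\ldots,j_k)\neq0$ and the last nonzero entry of $j$ is positive. We denote the index of this entry by $i(j)\geq1$. For an integer $N\geq2$, put
$$\gamma_N(\zeta)=\big(\zeta,\zeta^N,\ldots,\zeta^{N^k}\big),\qquad Q^N(\zeta)=\sum_{\max|j_i|\leq N/4}\widehat Q(j)\,\zeta^{j_0+j_1N+\cdots+j_kN^k}.$$
As usual, $O(N^{-\infty})$ stands for a quantity which is $O(N^{-l})$ for every $l$.

\begin{lemma}\label{lemsub}\mbox{ }
\begin{enumerate}[i)]
\item $Q^N$ is a polynomial, $|Q^N(\zeta)|\leq|\zeta|^{N/2}\sum_j|\widehat Q(j)|$ on $\overline\Delta$, and $\|Q^N\|_{L^2(\T)}\leq\|Q\|_{L^2(\T^{k+1})}$.
\item For every $l$, we have $\|Q^N-Q\circ\gamma_N\|_{\mathcal C^l(\T)}=O(N^{-\infty})$, uniformly for $Q$ in bounded subsets of $\mathcal C^\infty$.
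\item Let $f:\A\to\C^d$ be continuous. Let $E$ be the compact set formed by $f(\A)$ and by the discs of all the towers $f(\zeta)+Q(\zeta,\cdot)$, $\zeta\in\T$. Then ${\rm dist}(f+Q^N,E)\to0$ uniformly on $\A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The exponents in $Q^N$ are pairwise distinct. If $i=i(j)$, the exponent corresponding to $j$ is at least $N^i-\frac N4(1+N+\cdots+N^{i-1})\geq N^i/2$. This gives i). Point ii) follows from the rapid decay of $\widehat Q$.

To prove iii), let $\zeta_N=t_Nw_N\in\A$, with $t_N=|\zeta_N|$, be any sequence. Passing to a subsequence, we may assume that the limits $\theta_i=\lim t_N^{N^i}$ exist for $0\leq i\leq k$. We have $\theta_0>0$, and $\theta_i>0$ implies $\theta_0=\cdots=\theta_{i-1}=1$. Let $i$ be the largest index such that $\theta_i>0$. For each fixed $j$ with $\widehat Q(j)\neq0$,
$$t_N^{j_0+j_1N+\cdots+j_kN^k}\longrightarrow\begin{cases}1, & i(j)<i,\\ \theta_i^{j_i}, & i(j)=i,\\ 0, & i(j)>i.\end{cases}$$
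We now use dominated convergence in the sum defining $Q^N$. If $i=0$, we get $Q^N(\zeta_N)\to0$. If $i\geq1$, then $t_N\to1$, and we get
$$f(\zeta_N)+Q^N(\zeta_N)=Z_i\big(w_N^N,\ldots,w_N^{N^{i-1}},\theta_iw_N^{N^i}\big)+o(1),$$
where $Z$ is the tower $f(w_N)+Q(w_N,\cdot)$. In both cases the distance from $f(\zeta_N)+Q^N(\zeta_N)$ to $E$ tends to $0$.
\end{proof}

\subsection{Exact attachment}

Let $\Omega$, $\mathcal O$, $W$ and $\omega$ be as in Theorem \ref{theocollar}.

\begin{prop}\label{propattach}
Let $f$ be a holomorphic map from a neighborhood of $\overline R$ to $D$ such that $f(bR)\subset\Omega$. Then, for large $N$, there are attached curves $g_N:\overline R\to\overline D$, transverse to $bD$ and with the same $\ell$-jets as $f$ on $A$, such that $g_N\to f$ uniformly on compact subsets of $R$ and
\begin{equation}\label{eqL2}
\limsup_{N\to\infty}\|g_N-f\|_{L^2(bR)}\leq\max_{bR}\,\omega\circ f.
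\end{equation}
If $bD$ is real-analytic, then $g_N$ extends holomorphically across $bR$.
\end{prop}

\begin{proof}
Choose $s_0>0$ with $f(bR)\times[-s_0,s_0]\subset\mathcal O$. For $|s|\leq s_0$, define on $\T\times\T^k$
$$P_s(\zeta,\xi)=W_{f(\zeta),s}(\xi)-f(\zeta),\qquad V=\frac{\partial P_s}{\partial s}\Big|_{s=0}.$$
Lemma \ref{lemsub} applies to $P_s$ and to $\partial P_s/\partial s$. By Theorem \ref{theocollar} i),
\begin{equation}\label{eqlevel}
\rho(f+P_s)=s,\qquad 2\real\big(\partial\rho(f+P_0)V\big)=1.
\end{equation}

\smallskip

{\it Step 1: the boundary equation.} For $u\in\mathcal A^{1,\alpha}$, consider the map
$$G_u=f+\mathcal E\big(P_0^N+uV^N\big):\overline R\to\C^d.$$
It is holomorphic on $R$ and has the same $\ell$-jets as $f$ on $A$. On $bR$ we have
\begin{equation}\label{eqGu}
G_u=f+P_0^N+uV^N-\mathcal K\big(P_0^N+uV^N\big).
\end{equation}
By (\ref{eqK}) and Lemma \ref{lemsub} i), the last term is $O(r_2^{N/2})(1+\sup|u|)$ in each $\mathcal C^l$ norm. By Lemma \ref{lemsub} ii), it follows that $G_0=(f+P_0)\circ\gamma_N+O(N^{-\infty})$ in $\mathcal C^2(bR)$. Moreover, $V^N$ is bounded independently of $N$. Hence, for large $N$ and $\|u\|_{\mathcal A^{1,\alpha}}<1/N$, the set $G_u(bR)$ lies in a fixed compact subset of $\mathcal N$, and
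$$F(u)=\rho\circ G_u|_{bR}\in\mathcal C^{1,\alpha}$$
is a smooth function of $u$. Set $a=\partial\rho(G_0)V^N$ on $bR$, and $Lu=2\real(au)$.

The $\mathcal C^2$ norms of $\gamma_N$, $P_0^N$ and $V^N$ grow polynomially in $N$. Using (\ref{eqlevel}) and (\ref{eqGu}), we obtain
\begin{equation}\label{eqF}
\|F(0)\|=O(N^{-\infty}),\qquad\|F'(0)-L\|=O(N^{-\infty}),\qquad\|F''(u)\|\leq N^C,
\end{equation}
where $C$ denotes constants independent of $N$. In addition, $2\real a\to1$ uniformly and $\|a\|_{\mathcal C^2}\leq N^C$.

Let $\beta$ and $b$ be associated with $a$ as in Lemma \ref{lemlin}. We have $|\arg a|\leq\pi/2$ and $\|\arg a\|_{\mathcal C^2}\leq N^C$, hence $\|\beta\|_{\mathcal A^{1,\alpha}}\leq N^C$. The function $\real\beta$ is the conjugate function of $\arg a$. Splitting the singular integral which defines it at distance $N^{-C}$ from the singularity, we get
$$\sup|\real\beta|\leq C\log N.$$
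Therefore $e^\beta$ and $1/b$ have $\mathcal C^{1,\alpha}$ norms of polynomial growth. The right inverse $\Lambda\phi=e^\beta\mathcal S(\phi/2b)$ of $L$ thus satisfies $\|\Lambda\|\leq N^C$.

Fix $C$ for which this estimate and (\ref{eqF}) hold. On the ball $\|\phi\|\leq N^{-3C-1}$ of $\mathcal C^{1,\alpha}$, the map $\phi\mapsto\phi-F(\Lambda\phi)$ has derivative $(L-F'(\Lambda\phi))\Lambda$, whose norm is at most $1/N+O(N^{-\infty})$. Its value at $0$ is $O(N^{-\infty})$. For large $N$ it is therefore a contraction of this ball, and its fixed point $\phi$ is $O(N^{-\infty})$. Then $u=\Lambda\phi$ satisfies
$$F(u)=0,\qquad\|u\|_{\mathcal A^{1,\alpha}}=O(N^{-\infty}).$$
From now on we write $G=G_u$ for this solution.

\smallskip

{\it Step 2: regularity.} Near $bR$ we have $G=H+uV^N$, where $H=f+P_0^N-\mathcal K(P_0^N+uV^N)$ and $V^N$ are holomorphic across $bR$. We apply Lemma \ref{lemreg} to $\Phi(\zeta,w)=\rho(H(\zeta)+wV^N(\zeta))$. This is possible because $2\real\Phi_w=1+o(1)$ along the graph of $u|_\T$. Thus $u$ is smooth on $\overline\Delta$, and $G$ is smooth on $\overline R$. If $bD$ is real-analytic, so is the surface $\{\Phi=0\}$, and $G$ extends holomorphically across $bR$.

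\smallskip

{\it Step 3: the curve stays in $\overline D$.} For $-s_0\leq s\leq0$, put
$$G^s=G+\mathcal E\big(P_s^N-P_0^N\big).$$
As $N\to\infty$, we have $G^s=f+P_s^N+o(1)$ uniformly on $\A$, and $G^s=f+o(1)$ uniformly on $\overline R\setminus\A$. Let $E_s$ be the compact set formed by $f(\overline R)$ and by the discs of the towers $W_{f(\zeta),s}$, $\zeta\in bR$. By Lemma \ref{lemtower}, $E_0\subset\overline D$, and $E_s\subset D$ for $s<0$. By Lemma \ref{lemsub} iii), for each $s$ we have ${\rm dist}(G^s,E_s)\to0$ uniformly on $\overline R$. Since $\partial G^s/\partial s$ is bounded independently of $N$, it follows that ${\rm dist}(G^s,\overline D)\to0$ uniformly in $s$ as well. Hence, for large $N$, all the maps $\pi\circ G^s:\overline R\to X$ are defined, and $\pi\circ G^{-s_0}$ takes its values in $D$.

On $bR$, Lemma \ref{lemsub} ii) gives, uniformly in $s$,
$$G^s=(f+P_s)\circ\gamma_N+o(1),\qquad\frac{\partial G^s}{\partial s}=\frac{\partial P_s}{\partial s}\circ\gamma_N+o(1).$$
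By (\ref{eqlevel}), this implies $\frac{\partial}{\partial s}\rho(G^s)=1+o(1)$ on $bR$. Since $\rho(G^0)=0$ on $bR$, we see that $\pi\circ G^s(bR)\subset D$ for $-s_0\leq s<0$. By the continuity principle, $\pi\circ G^s(\overline R)\subset D$ for these values of $s$. Letting $s\to0$, we find that
$$g_N=\pi\circ G$$
maps $\overline R$ into $\overline D$. It maps $bR$ into $bD$ by Step 1.

\smallskip

Since $\pi\circ f=f$, the map $g_N$ has the same $\ell$-jets as $f$ on $A$. By Lemma \ref{lemsub} i) and (\ref{eqK}), $g_N\to f$ uniformly on compact subsets of $R$. In particular $g_N(R)\not\subset bD$ for large $N$. By Lemma \ref{lemhopf}, $g_N$ is then an attached curve, transverse to $bD$. Finally, $g_N-f=P_0^N+o(1)$ on $bR$, so that (\ref{eqL2}) follows from Lemma \ref{lemsub} i) and the definition of $\omega$.
\end{proof}

\section{Approximation and the disc formula}

\subsection{Approximation by attached curves}

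It remains to bring the boundary of a given curve into the collar $\Omega$. For this we rely on the following case of a theorem of B. Drinovec Drnov\v sek and F. Forstneri\v c (\cite{dr-fo}, Corollary 1.3).

\begin{theorem}\label{theodf}
Let $Y$ be a connected Stein manifold of dimension at least two, and let $f:\overline R\to Y$ be of class $\mathcal C^2$ and holomorphic on $R$. Then $f$ is the limit, uniformly on compact subsets of $R$, of proper holomorphic maps $R\to Y$ with the same $\ell$-jets as $f$ on $A$.
\end{theorem}

\begin{lemma}\label{lemlift}
Let $f:\overline R\to D$ be of class $\mathcal C^2$ and holomorphic on $R$, and let $c>\max\tau\circ f$. Then there is a sequence of holomorphic maps $f_i$ from neighborhoods of $\overline R$ to $D$, with the same $\ell$-jets as $f$ on $A$, such that $f_i\to f$ uniformly on compact subsets of $R$ and $\tau\circ f_i\to c$ uniformly on $bR$.
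\end{lemma}

\begin{proof}
The component $Y$ of $\{\tau<c\}$ which contains $f(\overline R)$ is Stein and relatively compact in $D$. Let $h:R\to Y$ be one of the proper maps given by Theorem \ref{theodf}. Then $\tau\circ h$ tends to $c$ at $bR$. For $t<1$ close to $1$, let $v_t(\zeta)=h(t\zeta)-h(\zeta)$ on the interior of $\A$, and set
$$h_t=h+\mathcal Ev_t=(1-\vartheta)h+\vartheta\,h(t\,\cdot)-\mathcal Kv_t.$$
This map is holomorphic in a neighborhood of $\overline R$ and has the same $\ell$-jets as $f$ on $A$. As $t\to1$, we have $v_t\to0$ uniformly on $\{r_1<|\zeta|\leq r\}$ for each $r<1$. In particular $\mathcal Kv_t\to0$ uniformly, by (\ref{eqK}). Consequently, $h_t\to h$ uniformly on compact subsets of $R$, ${\rm dist}(h_t,\overline Y)\to0$ uniformly on $\overline R$, and ${\rm dist}(h_t,\{\tau=c\})\to0$ uniformly on $bR$. A diagonal sequence of the maps $\pi\circ h_t$ has the required properties.
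\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}]
Choose $c>\max\tau\circ f$ so large that $\{\tau\geq c-1\}\subset\Omega$. For large $i$, Proposition \ref{propattach} applies to the maps $f_i$ of Lemma \ref{lemlift}, and the theorem follows.
\end{proof}

\subsection{The Perron--Bremermann envelope}

We use Poletsky's theorem in the following form \cite{po, bu-sc, ro}. If $\Phi$ is a bounded continuous function on a connected complex manifold $Y$, then
$$\mathcal P\Phi(x)=\inf\left\{\int_\T\Phi\circ f\ \Big|\ f:\overline\Delta\to Y\mbox{ holomorphic near }\overline\Delta,\ f(0)=x\right\}$$
is the largest plurisubharmonic minorant of $\Phi$ on $Y$.

\begin{proof}[Proof of Theorem \ref{theo2}]
Let $g$ be an attached disc with $g(0)=x$, and let $v$ be one of the functions in the definition of $u_\varphi$. Then $v\circ g$ is subharmonic and its upper limits at $\T$ are at most $\varphi\circ g$. Hence $v(x)\leq\int_\T\varphi\circ g$. This proves one inequality.

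For the other one, fix $\varepsilon>0$. Let $H\in\mathcal C(\overline D)$ be the harmonic extension of $\varphi$ with respect to the K\"ahler metric induced by $\C^d$. Plurisubharmonic functions are subharmonic for this metric. Since $H$ is bounded and uniformly continuous, there is $\delta>0$ such that, for all continuous maps $f,g:\T\to\overline D$,
\begin{equation}\label{eqH}
\|g-f\|_{L^2}<2\delta\quad\Longrightarrow\quad\int_\T H\circ g<\int_\T H\circ f+\varepsilon.
\end{equation}

For $c>\tau(x)$, let $D_c$ be the component of $\{\tau<c\}$ which contains $x$, and let $w_c$ be the largest plurisubharmonic minorant of $H$ on $D_c$. As $c\to\infty$, the functions $w_c$ decrease to a bounded plurisubharmonic function $w\leq H$ on $D$. In particular $w\leq u_\varphi$. In view of Theorem \ref{theocollar} ii), we can fix $c$ so large that
$$w_c(x)<u_\varphi(x)+\varepsilon,\qquad\{\tau\geq c-1\}\subset\Omega,\qquad\omega\leq\delta/2\ \mbox{ on }\{\tau\geq c-1\}.$$

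For $M>0$, consider the function $\Phi=H+M(c-\tau)$ on $D_c$. It coincides with $H$ on $bD_c$. By the maximum principle, $\mathcal P\Phi\leq H$ on $D_c$, and so $\mathcal P\Phi\leq w_c$. Hence there is a disc $f:\overline\Delta\to D_c$, holomorphic near $\overline\Delta$ and centered at $x$, such that
$$\int_\T H\circ f+M\int_\T(c-\tau\circ f)<u_\varphi(x)+\varepsilon.$$
Since $H$ is bounded and $c-\tau>0$ on $D_c$, for $M$ large enough we get
\begin{equation}\label{eqf}
\int_\T H\circ f<u_\varphi(x)+\varepsilon,\qquad\int_\T(c-\tau\circ f)<\delta^2.
\end{equation}

Let $f_i$ be the discs given by Lemma \ref{lemlift} with $R=\Delta$ and $A=\{0\}$. Recall that $\tau-|z|^2$ is plurisubharmonic. Thus, for every $r<1$,
$$\int_\T(\tau-|z|^2)\circ f(r\,\cdot)=\lim_{i\to\infty}\int_\T(\tau-|z|^2)\circ f_i(r\,\cdot)\leq c-\limsup_{i\to\infty}\|f_i\|^2_{L^2}.$$
The maps $f_i$ are uniformly bounded and converge to $f$ on compact subsets of $\Delta$, so they converge to $f$ weakly in $L^2(\T)$. Letting $r\to1$, we obtain
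$$\limsup_{i\to\infty}\|f_i-f\|^2_{L^2}=\limsup_{i\to\infty}\|f_i\|^2_{L^2}-\|f\|^2_{L^2}\leq\int_\T(c-\tau\circ f)<\delta^2.$$
Fix $i$ such that $\|f_i-f\|_{L^2}<\delta$ and $\tau\circ f_i\geq c-1$ on $\T$. By Proposition \ref{propattach}, there is an attached disc $g$ with $g(0)=x$ and $\|g-f_i\|_{L^2}<\delta$. From (\ref{eqH}) and (\ref{eqf}) we conclude that
$$\int_\T\varphi\circ g=\int_\T H\circ g<u_\varphi(x)+2\varepsilon.$$
As $\varepsilon$ is arbitrary, the proof is complete.
\end{proof}

\end{document}
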